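\documentclass[12pt,a4paper]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

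\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}

\numberwithin{equation}{section}

\begin{document}

\title[Maximal endomorphism rings of reductions]
      {Which maximal orders occur as endomorphism rings \\ of reductions of an elliptic curve?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $E$ be an elliptic curve over~$\Q$ without complex multiplication.
  We show that the endomorphism ring of $E$ modulo~$p$ is a maximal order for
  infinitely many ordinary primes~$p$, provided that $E$ has a rational isogeny
  of prime degree or that its discriminant satisfies a sign condition and a
  congruence. This covers a positive proportion of all elliptic curves over~$\Q$;
  no example seems to have been known. More precisely, we give an explicit set of
  fundamental discriminants of positive density such that all but
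  $O(X/(\log X)^{5/4})$ of its elements of size at most~$X$ are discriminants of
  endomorphism rings of ordinary reductions of~$E$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over~$\Q$ without complex multiplication, with
$j$-invariant~$j$ and minimal discriminant~$\Delta$. When $p$ is a prime of good
ordinary reduction, the endomorphism ring of the reduced curve~$E_p$ (over~$\F_p$
or, what is the same, over~$\Fbar_p$) is an imaginary quadratic order. We write~$D_p$
for its discriminant. Since the order contains the Frobenius endomorphism, we have
\[ a_p^2 - 4p = b_p^2 D_p \,, \]
where $a_p$ is the trace of Frobenius and $b_p$ is an integer.
We say that a discriminant~$D$ \emph{occurs for~$E$} if $D = D_p$ for some ordinary
prime~$p$. Such a prime divides the numerator of the nonzero number~$H_D(j)$, where
$H_D$ is the Hilbert class polynomial. So each~$D$ arises from only finitely many primes.

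\begin{Question} \label{Q:main}
  Which fundamental discriminants occur for~$E$? In particular, is $\End(E_p)$
  a maximal order for infinitely many ordinary primes~$p$?
\end{Question}

The order $\End(E_p)$ is certainly maximal when $a_p^2 - 4p$ is squarefree.
David and Jim\'enez Urroz~\cite{DJ} determine how often this happens on average
over~$E$. For a single curve, Akhtari, David, Hahn and Thompson~\cite{ADHT} state
a conjectural density and prove that it is an upper bound. The Chebotarev density
theorem controls~$D_p$ at any finite set of primes, see Zarhin~\cite{Zarhin}.
But the conductor of~$\End(E_p)$ may have prime factors of size about~$\sqrt{p}$, and
the effective forms of that theorem do not reach so far, even with the Riemann
hypothesis for Dedekind zeta functions. For the typical size of~$D_p$
see~\cite{CF}, and for a recent study of reductions with prescribed complex
multiplication by means of class polynomials see Wang~\cite{Wang}.

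There are two known ways of producing infinitely many primes from the
numbers~$H_D(j)$. Elkies~\cite{Elkies1987} uses their signs and quadratic reciprocity;
the primes he obtains are supersingular. Charles~\cite{Charles} compares a height with
its local contributions; this does not tell whether the primes obtained are ordinary
or supersingular. As far as we know, the second part of Question~\ref{Q:main} has not
been answered for any curve.

\begin{Definition} \label{D:DE}
  Let $\CD$ be the set of fundamental discriminants $D < -4$. Let $\delta$ be the
  discriminant of the field $\Q(\sqrt{|\Delta|})$ (so $\delta = 1$ when $|\Delta|$
  is a square). We write $\CD_E$ for the set of all $D \in \CD$ that satisfy one of
  the following conditions.
  \begin{enumerate}[\upshape(D1)]
    \item \label{D1} $E$ has a $\Q$-rational subgroup of prime order~$\ell$, and $\ell$
          splits in~$\Q(\sqrt{D})$.
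    \item \label{D2} $\Delta > 0$, $D$ is odd, and $\delta$ divides~$D$.
    \item \label{D3} $\Delta < 0$, $8$ divides~$D$, and $D/\delta$ is a fundamental discriminant.
  \end{enumerate}
\end{Definition}

\begin{Remark} \label{R:nonempty}
  The set $\CD_E$ is nonempty exactly when $E$ has a rational isogeny of prime
  degree, or $\Delta > 0$ and $\delta$ is odd, or $\Delta < 0$ and
  $\delta \not\equiv 4 \bmod 8$. It then contains $\gg X$ elements with $|D| \le X$
  for large~$X$. This is clear for~\ref{D1}. For the other two conditions, let $m$ run
  through the squarefree integers $m > 3$ with $m \equiv 3 \bmod 4$ that are prime
  to~$\delta$. Take $D = -8 \delta m$ when $\Delta < 0$ and $\delta$ is odd, and
  $D = -\delta m$ otherwise.
\end{Remark}

Our main result says that \emph{almost every $D \in \CD_E$ occurs for~$E$}: the number
of exceptions with $|D| \le X$ is $O(X/(\log X)^{5/4})$. So the second part of
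Question~\ref{Q:main} has a positive answer for the curves in Remark~\ref{R:nonempty}.
They make up a positive proportion of all elliptic curves over~$\Q$. The bound is
also small enough to detect prime discriminants in arithmetic progressions.
For curves with $\CD_E = \emptyset$ the question remains open.

The reason behind the result can be seen in a small example. If $\Delta$ is a square,
then $j = 1728 + t^2$ with $t \in \Q$, and
\[ H_{-7}(j) = j + 3375 = t^2 + 7 \cdot 27^2 \,. \]
So no prime other than~$3$ that is inert in~$\Q(\sqrt{-7})$ can divide the numerator.
In general, each of the conditions \ref{D1}--\ref{D3} provides a cover of the $j$-line
on which $E$ gives a rational point and which carries a CM point of discriminant~$D$
whose field of definition contains~$\sqrt{D}$. We show that the two points can meet at
a supersingular prime~$p$ (outside a fixed finite set) only if $p \le 4|D|$, and that
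they do so rarely. Since supersingular primes are sparse, they cannot account for the
height of the CM point. So the two points must meet at an ordinary prime.

The plan of playing off a height against local terms that are estimated by counting
lattice points is taken from Charles~\cite{Charles}; see also Shankar and
Tang~\cite{ST}. There the local terms are bounded at finitely many places. Here we have
to bound them at all supersingular primes at once, which is done in
Proposition~\ref{P:ss}. The conditions \ref{D2} and~\ref{D3} exploit Serre's
observation~\cite{Serre} that $\sqrt{\Delta}$ lies both in~$\Q(E[2])$ and in an abelian
extension of~$\Q$.

We construct the covers in Section~\ref{S:admissible} and set up the heights in
Section~\ref{S:heights}. Sections \ref{S:real} and~\ref{S:finite} contain the local
estimates. The main result and its consequences are stated precisely and proved in
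Section~\ref{S:main}.

\subsection*{AI declaration}

This paper was written by Claude, an AI model. The proofs do not depend on computer
calculations, and they have not been formally verified.

\section{Admissible discriminants} \label{S:admissible}

For each $D \in \CD$ we fix a square root $\sqrt{D} \in \Qbar$. We write $\CO_D$ for
the ring of integers of~$\Q(\sqrt{D})$ and $h(D)$ for its class number.
A \emph{singular modulus of discriminant~$D$} is the $j$-invariant of an elliptic
curve~$A$ over~$\Qbar$ with $\End(A) \cong \CO_D$. There are $h(D)$ of these; they are
algebraic integers and form one Galois orbit. See \cite{Cox} or~\cite{Lang} for the
theory of complex multiplication.

For $\alpha \in \CO_D$ we denote by $[\alpha] = [\alpha]_A$ the endomorphism of~$A$ that
acts on the tangent space as multiplication by~$\alpha$. With this normalization,
every homomorphism between two such curves commutes with~$[\alpha]$, and
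\begin{equation} \label{E:normal}
  ([\alpha]_A)^\sigma = [\sigma \alpha]_{A^\sigma}
\end{equation}
for every automorphism~$\sigma$ of the ground field.

\begin{Definition} \label{D:admissible}
  A \emph{pointed cover} for~$E$ is a triple $(C, \varphi, P)$, where $C$ is a smooth
  projective geometrically integral curve over~$\Q$, $\varphi \colon C \to \PP^1$ is a
  nonconstant morphism over~$\Q$, and $P \in C(\Q)$ is a point with $\varphi(P) = j$
  at which $\varphi$ is unramified.

  We say that $D \in \CD$ is \emph{admissible} for $(C, \varphi, P)$ if there is
  $z \in C(\Qbar)$ such that $\varphi(z)$ is a singular modulus of discriminant~$D$
  and $\sqrt{D} \in \Q(z)$.
\end{Definition}

Note that $j \ne 0, 1728$, since $E$ has no complex multiplication.
The first source of admissible discriminants is given by Heegner points.

\begin{Lemma} \label{L:isogeny}
  Let $G \subset E$ be a $\Q$-rational subgroup of prime order~$\ell$. Then $X_0(\ell)$,
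  with its map to the $j$-line and the point $(E, G)$, is a pointed cover for~$E$.
  Every $D \in \CD$ such that $\ell$ splits in~$\Q(\sqrt{D})$ is admissible for it.
\end{Lemma}

\begin{proof}
  The map to the $j$-line is unramified outside $\{0, 1728, \infty\}$, which gives the
  first claim. Let $\fl$ be a prime of~$\CO_D$ above~$\ell$, let $A$ be a curve with
  $\End(A) \cong \CO_D$, and set $z = (A, A[\fl])$. By~\eqref{E:normal}, we have
  $\sigma z = (A^\sigma, A^\sigma[\sigma \fl])$ for $\sigma \in \Gal(\Qbar/\Q)$.
  Every isomorphism $A^\sigma \to A$ maps $A^\sigma[\sigma \fl]$ to~$A[\sigma \fl]$.
  So $\sigma z = z$ implies $A[\sigma \fl] = A[\fl]$ and therefore $\sigma \fl = \fl$.
  As $\ell$ splits, $\sigma$ then fixes~$\sqrt{D}$.
\end{proof}

For the second source we need the class of $\xi - 1728$ modulo squares when $\xi$ is a
singular modulus. Results of this kind go back to Weber; we include a proof.

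\begin{Lemma} \label{L:weber}
  Let $\xi$ be a singular modulus of discriminant $D \in \CD$.
  \begin{enumerate}[\upshape(1)]
    \item If $D$ is odd, then $D (\xi - 1728)$ is a nonzero square in~$\Q(\xi)$.
    \item If $8$ divides~$D$, then $-D (\xi - 1728)$ is a nonzero square in~$\Q(\xi)$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Let $k = \Q(\xi)$, and for $c \in k^\times$ let $\chi_c$ be the character
  $\sigma \mapsto \sigma(\sqrt{c})/\sqrt{c}$ of~$\Gal(\Qbar/k)$. Take an elliptic curve~$A$
  over~$k$ with $j$-invariant~$\xi$. Since $\xi - 1728 = c_6(A)^2/\Delta(A) \ne 0$, the
  value $\chi_{\xi - 1728}(\sigma)$ is the sign of the permutation that $\sigma$ induces
  on the three points of order~$2$ of~$A$. The $2$-adic Tate module of~$A$ is free of
  rank~$1$ over $\CO_D \otimes \Z_2$. After choosing a generator, we see
  from~\eqref{E:normal} that $\sigma$ acts on it as $\alpha \mapsto u_\sigma \cdot \sigma\alpha$
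  with a unit~$u_\sigma$.
  \begin{enumerate}[(1)]
    \item The ring $\CO_D/2\CO_D$ is $\F_4$ or $\F_2 \times \F_2$. In both cases,
          multiplication by a unit is an even permutation of the three nonzero elements,
          and conjugation is a transposition. So $\chi_{\xi - 1728} = \chi_D$.
    \item Here $\CO_D = \Z[\sqrt{-m}]$ with $m \equiv 2 \bmod 4$, and conjugation is trivial
          modulo~$2$. Write $u_\sigma = a + b \sqrt{-m}$; then $a$ is odd. Multiplication
          by~$u_\sigma$ is trivial modulo~$2$ when $b$ is even and is a transposition when $b$
          is odd. So $\chi_{\xi - 1728}(\sigma) \equiv a^2 + m b^2 \bmod 4$. On the other
          hand, the determinant of~$\sigma$ on the Tate module is $\chi_D(\sigma) (a^2 + m b^2)$.
          It is given by the cyclotomic character, so it is congruent to~$\chi_{-1}(\sigma)$
          modulo~$4$. Hence $\chi_{\xi - 1728} = \chi_{-D}$.
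    \qedhere
  \end{enumerate}
\end{proof}

\begin{Lemma} \label{L:disc}
  The line $C = \PP^1$, with the map $\varphi(t) = 1728 + t^2/\Delta$ and the point
  $t = c_6(E)$, is a pointed cover for~$E$. Every $D \in \CD$ that satisfies \ref{D2}
  or~\ref{D3} is admissible for it.
\end{Lemma}

\begin{proof}
  The first claim holds because $j = 1728 + c_6(E)^2/\Delta$ and $c_6(E) \ne 0$.
  Let $\xi$ be a real singular modulus of discriminant~$D$, so that $\Q(\xi)$ consists of
  the real numbers in the Hilbert class field of~$\Q(\sqrt{D})$. Under either condition,
  $D/\delta$ is a fundamental discriminant prime to~$\delta$. By genus theory, $\sqrt{\delta}$
  lies in the Hilbert class field, and so $|\Delta|$ is a square in~$\Q(\xi)$.

  Let $z$ be a square root of $\Delta (\xi - 1728)$. Then $\varphi(z) = \xi$; in particular,
  $\xi \in \Q(z)$. By Lemma~\ref{L:weber} and the condition on the sign of~$\Delta$,
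  the number $z^2/D$ is a nonzero square in~$\Q(\xi)$. So $\sqrt{D} \in \Q(z)$.
\end{proof}

\section{Local heights} \label{S:heights}

We now fix a pointed cover $(C, \varphi, P)$ for~$E$. Implied constants may depend
on~$E$ and on the cover, but on nothing else. For each place~$v$ of~$\Q$ we fix an
embedding of~$\Qbar$ into~$\Qbar_v$, and we extend the usual absolute value~$|\cdot|_v$
to~$\Qbar_v$.

By the Riemann--Roch theorem there is a function $u \in \Q(C)$ whose only pole is~$P$.
Let $n \ge 1$ be the order of this pole.

\begin{Definition}
  For $z \in C(\Qbar_v)$ we set
  \[ \lambda_v(z) = \frac{1}{n} \log \max\{1, |u(z)|_v\} \,, \]
  with the convention that $\lambda_v(P) = \infty$.
\end{Definition}

\begin{Lemma} \label{L:local}
  There are numbers $c_v \ge 0$, all but finitely many of them zero, such that the
  sets $U_v = \{z \in C(\Qbar_v) : \lambda_v(z) > c_v\}$ have the following properties.
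  \begin{enumerate}[\upshape(1)]
    \item \label{L:local1} $\varphi$ is injective on~$U_v$.
    \item \label{L:local2} $\bigl|\lambda_v(z) + \log |\varphi(z) - j|_v\bigr| \le c_v$ for
          $z \in U_v \setminus \{P\}$. In particular, $|\varphi(z) - j|_v < 1$ on~$U_v$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  The function $\varphi - j$ is a uniformizer at~$P$, and $u \cdot (\varphi - j)^n$ is
  regular and nonzero at~$P$. For all but finitely many primes~$p$, the curve~$C$ has good
  reduction, these two statements remain true modulo~$p$, and the reduction of~$u$ has no
  pole other than the reduction of~$P$. Then $\{\lambda_p > 0\}$ is the residue disk of~$P$.
  The function $\varphi - j$ maps it bijectively to the open unit disk, and
  $|u \cdot (\varphi - j)^n|_p = 1$ on it. So we can take $c_p = 0$.

  For any other place~$v$, there is a neighborhood of~$P$ on which $\varphi$ is injective and
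  $\log |u \cdot (\varphi - j)^n|_v$ is bounded. Since $P$ is the only pole of~$u$, this
  neighborhood contains $\{\lambda_v > c\}$ for large~$c$. So every sufficiently large~$c_v$
  will do.
\end{proof}

\begin{Definition}
  Let $S$ be the finite set that consists of $\infty$, $2$, $3$, the primes of bad
  reduction of~$E$, the primes dividing the numerator of $j (j - 1728)$, and the primes~$p$
  with $c_p \ne 0$.

  For each admissible~$D$, choose a point~$z$ as in Definition~\ref{D:admissible} and let
  $Z_D \subset C(\Qbar)$ be its Galois orbit. Let $Z(X)$ be the union of the~$Z_D$ over the
  admissible~$D$ with $|D| \le X$. We set
  \[ \Lambda_v(D) = \sum_{z \in Z_D} \lambda_v(z) \qquad\text{and}\qquad
     N_v(X, T) = \#\{z \in Z(X) : \lambda_v(z) > T\} \,.
  \]
\end{Definition}

Note that $P \notin Z_D$ and that $h(D) \le \#Z_D \le h(D) \deg \varphi$.
Admissibility will be used only through the following observation.

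\begin{Lemma} \label{L:moves}
  Let $z \in Z_D \cap U_v$, and let $\sigma \in \Gal(\Qbar_v/\Q_v)$ satisfy
  $\sigma \sqrt{D} = -\sqrt{D}$. Then $\sigma \varphi(z) \ne \varphi(z)$.
\end{Lemma}

\begin{proof}
  We have $\sigma z \ne z$, because $\sqrt{D} \in \Q(z)$. Both points lie in~$U_v$, so
  Lemma~\ref{L:local}~\ref{L:local1} applies.
\end{proof}

\begin{Lemma} \label{L:ordinary}
  Let $p \notin S$ be an ordinary prime with $\Lambda_p(D) > 0$. Then $D_p = D$.
\end{Lemma}

\begin{proof}
  By Lemma~\ref{L:local}~\ref{L:local2}, some singular modulus of discriminant~$D$ has the
  same image in~$\Fbar_p$ as~$j$. So $\CO_D$ embeds into the quadratic order~$\End(E_p)$.
  Since $\CO_D$ is maximal, the embedding is an isomorphism.
\end{proof}

We write $\hgt$ for the absolute logarithmic Weil height.

\begin{Proposition} \label{P:height}
  For admissible~$D$ with $|D|$ sufficiently large, we have
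  \[ \sum_v \Lambda_v(D) \gg h(D) \log |D| \,. \]
\end{Proposition}

\begin{proof}
  The sum equals $\#Z_D \cdot \hgt(u(z))/n$, where $z \in Z_D$. Since $u$ and~$\varphi$ are
  nonconstant functions on the same curve, $\hgt(\varphi(z)) \ll \hgt(u(z)) + 1$.
  Finally, by Bilu, Habegger and K\"uhne~\cite[Section~4]{BHK}, there are absolute
  constants $c, c' > 0$ such that $\hgt(\xi) \ge c \log |D| - c'$ for every singular
  modulus~$\xi$ of discriminant~$D$.
\end{proof}

It remains to show that for most~$D$, the places in~$S$ and the supersingular primes
together contribute less than this.

\section{The real place} \label{S:real}

\begin{Proposition} \label{P:real}
  For all sufficiently large~$T$ and all $X \ge 1$, we have
  \[ N_\infty(X, T) \ll X^{3/2} e^{-2T} \,. \]
\end{Proposition}

\begin{proof}
  Let $J$ be the $j$-function on the upper half-plane. It is real on the two lines with
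  real parts $0$ and~$1/2$, and it takes every real value there. Fix~$\tau_0$ on one of
  these lines with $J(\tau_0) = j$. As $j \ne 0, 1728$, we have $J'(\tau_0) \ne 0$.

  Let $z \in Z_D$ with $|D| \le X$ and $\lambda_\infty(z) > T$. By
  Lemma~\ref{L:local}~\ref{L:local2}, we can write $\varphi(z) = J(\tau)$ with
  $|\tau - \tau_0| \le \eps$, where $\eps$ is a fixed multiple of~$e^{-T}$. There are
  integers $a > 0$, $b$ and~$c$ with $a \tau^2 + b \tau + c = 0$ and $b^2 - 4ac = D$.
  They determine~$z$, by Lemma~\ref{L:local}~\ref{L:local1}. We have
  \[ \operatorname{Im} \tau = \frac{\sqrt{|D|}}{2a} \,, \qquad
     b = -2a \operatorname{Re} \tau \,, \qquad c = a |\tau|^2 \,.
  \]
  So $a \ll \sqrt{X}$, and for given~$a$, each of $b$ and~$c$ lies in a fixed interval of
  length~$O(a \eps)$.

  By Lemma~\ref{L:moves}, applied to complex conjugation, $J(\tau)$ is not real. So
  $\operatorname{Re} \tau - \operatorname{Re} \tau_0$ is a \emph{nonzero} multiple
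  of~$1/(2a)$, which shows that $a \eps \ge 1/2$. Hence there are $O(a^2 \eps^2)$
  possibilities for~$(b, c)$. Summing over~$a$ gives the claim.
\end{proof}

\section{Lattices of endomorphisms} \label{S:finite}

Let $p$ be a prime with $|j|_p \le 1$. Let $R$ be the ring of integers of the algebraic
closure, inside~$\C_p$, of the completed maximal unramified extension of~$\Q_p$.
It is a union of complete discrete valuation rings with residue field~$\Fbar_p$, and
$\Gal(\Qbar_p/\Q_p)$ acts on it. We normalize the valuation by $v_p(p) = 1$, and for a
rational number $r > 0$ we set $\fa_r = \{y \in R : v_p(y) \ge r\}$. A subscript~$0$
denotes the special fiber.

We fix an elliptic curve~$\CE$ over~$R$ with $j$-invariant~$j$. When $p \notin S$, we take
the curve that comes from the smooth model of~$E$ over~$\Z_p$. By
rigidity~\cite[Section~2.4]{KM}, the reduction map
$\End(\CE \bmod \fa_r) \to \End(\CE_0)$ is injective, and we view it as an inclusion.

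\begin{Definition}
  Let $L$ be the group of elements of trace zero in~$\End(\CE_0)$, and set
  $L_r = L \cap \End(\CE \bmod \fa_r)$.
\end{Definition}

The group $L$ has rank~$1$ when $\CE_0$ is ordinary and rank~$3$ when it is supersingular.
It is a Euclidean lattice, with
\[ \langle x, y \rangle = -\tfrac{1}{2} (xy + yx) \in \tfrac{1}{2} \Z
   \qquad\text{and}\qquad \langle x, x \rangle = -x^2 = \deg x \,.
\]
In particular, nonzero vectors have length at least~$1$. We will use the standard fact
that a lattice of rank at most~$3$ with successive minima~$\mu_i$ contains
\begin{equation} \label{E:count}
  \ll \prod_i \Bigl(1 + \frac{B}{\mu_i}\Bigr)
\end{equation}
vectors of length at most~$B$.

The action on the tangent space gives ring homomorphisms
$\End(\CE \bmod \fa_r) \to R/\fa_r$ and $\End(\CE_0) \to \Fbar_p$. We denote both by~$\theta$.
They lead to a weak form of the bounds of Gross and Zagier~\cite{GZ} and
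Kaneko~\cite{Kaneko} for pairs of endomorphisms.

\begin{Lemma} \label{L:minima}
  Let $M \subset L$ be a subgroup of rank at least~$2$, with first two successive
  minima $\mu_1$ and~$\mu_2$. Then $\mu_1 \mu_2 \ge p^{1/2}/2$. If $M \subset L_r$, then
  $\mu_1 \mu_2 \ge p^{r/2}/2$.
\end{Lemma}

\begin{proof}
  Let $x, y \in M$ be independent vectors of lengths $\mu_1$ and~$\mu_2$. The number
  \[ 4 \langle x, x \rangle \langle y, y \rangle - 4 \langle x, y \rangle^2
       = 4 x^2 y^2 - (xy + yx)^2
  \]
  is a positive integer, and it is at most $4 \mu_1^2 \mu_2^2$. It is killed by~$\theta$, since
  $\theta$ takes values in a commutative ring. So it is divisible by~$p$, and it lies
  in~$\fa_r$ when $x, y \in L_r$.
\end{proof}

\begin{Definition}
  Let $\xi$ be a singular modulus of discriminant $D \in \CD$. We say that $x \in L_r$ is
  \emph{attached to~$\xi$ at level~$r$} if there are an elliptic curve~$A$ over~$R$ with
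  $j$-invariant~$\xi$ and an isomorphism between $A$ and~$\CE$ modulo~$\fa_r$ under which
  $[\sqrt{D}]_A$ corresponds to~$x$.
\end{Definition}

In this case $\deg x = |D|$ and $\theta(x) = \sqrt{D} \bmod \fa_r$. The second part of the
next lemma is the uniqueness in Deuring's lifting theorem.

\begin{Lemma} \label{L:attached}
  Set $w = 1$ if $p \notin S$ and $w = 12$ if $p \in S$.
  \begin{enumerate}[\upshape(1)]
    \item \label{L:attached1} If $\xi$ is a singular modulus with discriminant in~$\CD$ and
          $0 < r \le v_p(\xi - j)/w$, then some element is attached to~$\xi$ at level~$r$.
    \item \label{L:attached2} An element of~$L$ is attached to at most one singular modulus,
          whatever the levels.
  \end{enumerate}
\end{Lemma}

\begin{proof} \strut
  \begin{enumerate}[(1)]
    \item As $\xi$ is integral, there is an elliptic curve~$A$ over~$R$ with
          $j$-invariant~$\xi$. Both $A$ and~$\CE$ are defined over a complete discrete valuation
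          ring $W \subset R$ with residue field~$\Fbar_p$. Let $\varpi$ be a uniformizer.
          By \cite[Prop.~2.3]{GZ},
          \[ v_p(\xi - j) = v_p(\varpi) \sum_{m \ge 1} \tfrac{1}{2} \#\Isom_{W/\varpi^m}(A, \CE) \,. \]
          Each term of the sum is at most $\frac{1}{2} \#\Aut(\CE_0) \le w$. So the curves are
          isomorphic modulo~$\varpi^m$ for some~$m$ with $m \, v_p(\varpi) \ge v_p(\xi - j)/w$.
    \item The degree of the element determines~$D$. So let $A$ and~$A'$ be curves over~$R$
          with endomorphism ring~$\CO_D$, and let $g \colon A_0 \to A'_0$ be an isomorphism that
          commutes with~$[\sqrt{D}]$, hence with all of~$\CO_D$. We must show that $A \cong A'$.

          Every ideal class contains an ideal of norm prime to~$p$, so there is an isogeny
          $\psi \colon A \to A'$ whose degree~$N$ is prime to~$p$. The endomorphism
          $\hat{\psi}_0 \circ g$ of~$A_0$ commutes with~$\CO_D$. It therefore lies
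          in~$\Q(\sqrt{D})$, and being integral, it equals $[\alpha]_0$ for some $\alpha \in \CO_D$.
          So $\psi \circ [\alpha]$ reduces to~$N g$. Reduction is injective on $N$-torsion points,
          so $\psi \circ [\alpha]$ kills~$A[N]$. Hence it is $N$~times an isogeny $A \to A'$ of
          degree $\deg g = 1$.
    \qedhere
  \end{enumerate}
\end{proof}

We first deal with the finitely many primes in~$S$.

\begin{Proposition} \label{P:bad}
  Let $p \in S$ be any prime. For all sufficiently large~$T$ and all $X \ge 1$, we have
  \[ N_p(X, T) \ll X^{3/2} e^{-T/24} \,. \]
\end{Proposition}

\begin{proof}
  If $|j|_p > 1$, then no~$Z_D$ meets~$U_p$, because singular moduli are integral. If
  $|j|_p \le 1$ and $\CE_0$ is ordinary, then $Z_D$ meets~$U_p$ for at most one~$D$, as in
  Lemma~\ref{L:ordinary}. In both cases $N_p(X, T) = 0$ for all~$X$ when $T$ is large.
  So assume that $\CE_0$ is supersingular.

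  Set $r = \lfloor (T - c_p)/(12 \log p) \rfloor$, and let $T$ be so large that $r \ge 3$.
  Consider $z \in Z_D$ with $|D| \le X$ and $\lambda_p(z) > T$, and set $\xi = \varphi(z)$.
  Then $v_p(\xi - j) \ge 12 r$ by Lemma~\ref{L:local}~\ref{L:local2}, so some~$x$ is attached
  to~$\xi$ at level~$r$. It has length at most~$\sqrt{X}$, and it determines~$\xi$ and
  hence~$z$. So it is enough to count the vectors of length at most~$\sqrt{X}$ in~$L_r$,
  assuming that at least one such point~$z$ exists.

  Since $\CE_0$ is supersingular, $p$ does not split in~$\Q(\sqrt{D})$, by Deuring's
  theorem \cite[Ch.~13, Thm.~12]{Lang}. So there is $\sigma \in \Gal(\Qbar_p/\Q_p)$ with
  $\sigma \sqrt{D} = -\sqrt{D}$. We have $v_p(\sigma \xi - j) = v_p(\xi - j)$, so some~$x'$ is
  attached to~$\sigma \xi$ at level~$r$. Lemma~\ref{L:moves} gives $\sigma \xi \ne \xi$, and so
  $x' \ne x$. We also have $x' \ne -x$, since $\theta(x + x') = 2 \sqrt{D}$ and
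  $v_p(2 \sqrt{D}) \le 5/2 < r$. As $x$ and~$x'$ have the same length, they are independent.

  So the successive minima of~$L_r$ satisfy $\mu_1 \le \mu_2 \le \sqrt{X}$, and all of them are
  at least~$1$. By \eqref{E:count} and Lemma~\ref{L:minima},
  \[ N_p(X, T) \ll \frac{X^{3/2}}{\mu_1 \mu_2} \ll X^{3/2} p^{-r/2} \ll X^{3/2} e^{-T/24} \,. \qedhere \]
\end{proof}

Now let $p \notin S$ be a supersingular prime. Here we need bounds that are uniform in~$p$.
Let $F$ be the Frobenius endomorphism of~$E_p$. Since $p \ge 5$, we have $F \in L$ and
$F^2 = -p$. As $\theta(F) = 0$ in~$\Fbar_p$, the integer $xF + Fx$ is divisible by~$p$ for
every $x \in L$. So we can define a homomorphism $a \colon L \to \Z$ by
\[ xF + Fx = p \, a(x) \,, \qquad\text{equivalently,}\qquad x + F x F^{-1} = -a(x) F \,. \]

\begin{Lemma} \label{L:key}
  Let $p \notin S$ be a supersingular prime and let $z \in Z_D \cap U_p$. Set
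  $\xi = \varphi(z)$ and $r = v_p(\xi - j)$, and let $x$ be attached to~$\xi$ at level~$r$. Then
  \[ a(x) \ne 0 \qquad\text{and}\qquad \lambda_p(z) \le \bigl(1 + 2 v_p(a(x))\bigr) \log p \,. \]
\end{Lemma}

\begin{proof}
  Again, $p$ does not split in~$\Q(\sqrt{D})$. So there is $\sigma \in \Gal(\Qbar_p/\Q_p)$ that
  induces the $p$th power map on~$\Fbar_p$ and satisfies $\sigma \sqrt{D} = -\sqrt{D}$.
  (If $p$ is inert, then every lift of the $p$th power map has this property. If $p$ is
  ramified, then we can adjust a lift by an element of the inertia group.)

  We apply~$\sigma$ to the curve~$A$ and the isomorphism that give rise to~$x$. Since $\CE$ is
  defined over~$\Z_p$, we obtain an isomorphism between $A^\sigma$ and~$\CE$ modulo~$\fa_r$.
  By~\eqref{E:normal}, it identifies $[-\sqrt{D}]_{A^\sigma}$ with~$x^\sigma$. On the special
  fiber we have $x^\sigma F = F x$. This shows that $x' = -F x F^{-1}$ is attached
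  to~$\sigma \xi$ at level~$r$.

  By Lemmas \ref{L:moves} and~\ref{L:attached}~\ref{L:attached2}, the element
  $x - x' = -a(x) F$ of~$L_r$ is nonzero. So $a(x) \ne 0$. Moreover,
  $\theta(x - x') = \sqrt{D} - \sqrt{D} = 0$ in~$R/\fa_r$. Hence the integer
  $(x - x')^2 = -a(x)^2 p$ lies in~$\fa_r$, which means that $r \le 1 + 2 v_p(a(x))$.
  Finally, $\lambda_p(z) = r \log p$, since $c_p = 0$.
\end{proof}

\begin{Proposition} \label{P:ss}
  Uniformly for supersingular primes $p \notin S$, $X \ge 1$ and $T \ge 0$, we have
  \[ \sum_{z \in Z(X)} \lambda_p(z) \ll X^{3/2} \, \frac{\log p}{p}
     \qquad\text{and}\qquad N_p(X, T) \ll X^{3/2} e^{-T/2} \,.
  \]
\end{Proposition}

\begin{proof}
  We claim that for every integer $k \ge 0$,
  \begin{equation} \label{E:slices}
    \#\{x \in L : \deg x \le X,\ a(x) \ne 0,\ p^k \mid a(x)\} \ll \frac{X^{3/2}}{p^{k+1}} \,.
  \end{equation}
  For $x$ in this set, the Cauchy--Schwarz inequality gives
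  $p \, |a(x)| = 2 |\langle x, F \rangle| \le 2 \sqrt{X p}$. As $a(x) \ne 0$, the set is empty
  unless $p \le 4X$, and $a$ takes at most $4 p^{-k} \sqrt{X/p}$ values on it. Two elements of
  the set with the same value of~$a$ differ by a vector of length at most~$2 \sqrt{X}$ in the
  lattice $\ker a$, which has rank~$2$. By \eqref{E:count} and Lemma~\ref{L:minima}, the number
  of such vectors is
  \[ \ll 1 + \sqrt{X} + \frac{X}{\sqrt{p}} \ll \frac{X}{\sqrt{p}} \,, \]
  where we have used $p \le 4X$. This proves~\eqref{E:slices}.

  To each $z \in Z(X)$ with $\lambda_p(z) > 0$ we assign an element~$x$ as in Lemma~\ref{L:key}.
  By Lemmas \ref{L:attached} and~\ref{L:local}~\ref{L:local1}, this is possible, and $x$
  determines~$z$. Grouping the points by $k = v_p(a(x))$, we obtain
  \[ \sum_{z \in Z(X)} \lambda_p(z) \ll \sum_{k \ge 0} (2k + 1) \log p \cdot \frac{X^{3/2}}{p^{k+1}}
       \ll X^{3/2} \, \frac{\log p}{p} \,.
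  \]
  For the second bound, let $k \ge 0$ be minimal with $p^{2k+1} > e^T$. Then $\lambda_p(z) > T$
  implies $p^k \mid a(x)$, and we have $p^{k+1} > e^{T/2}$. So \eqref{E:slices} applies again.
\end{proof}

Note that it is essential here that $a(x) \ne 0$. The plane $\ker a$ may contain short
vectors however large~$p$ is, and we have no useful bound for their contribution.

\section{The main result} \label{S:main}

We need two more results from the literature.
\begin{enumerate}[\upshape(A)]
  \item \label{F:elkies} The curve $E$ has $O(Y^{3/4})$ supersingular primes $p \le Y$.
        See Elkies~\cite{Elkies1991}.
  \item \label{F:GS} For large~$X$, all but $O(X^{1/2})$ of the $D \in \CD$ with $X/2 < |D| \le X$
        satisfy $h(D) \gg \sqrt{X}/\log\log X$. Indeed, by \cite[Prop.~2.2]{GS}, all but
        $O(X^{1/2})$ primitive characters~$\chi$ of conductor at most~$X$ satisfy
        \[ L(1, \chi) = (1 + o(1)) \prod_{q \le (\log X)^5} \Bigl(1 - \frac{\chi(q)}{q}\Bigr)^{-1} \,, \]
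        where $q$ runs through the primes. Now use Mertens' theorem and the class number formula.
\end{enumerate}

\begin{Theorem} \label{T:main}
  Let $E$ be an elliptic curve over~$\Q$ without complex multiplication, and fix a pointed
  cover for~$E$. Then for all but
  \[ O\Bigl(\frac{X}{(\log X)^{5/4}}\Bigr) \]
  of the admissible discriminants~$D$ with $|D| \le X$, there is a prime~$p$ of good ordinary
  reduction such that $\End(E_p) \cong \CO_D$. The same holds for the $D \in \CD_E$ with
  $|D| \le X$.
\end{Theorem}

\begin{proof}
  The curve~$E$ has only finitely many rational subgroups of prime order~\cite{Serre}. So by
  Lemmas \ref{L:isogeny} and~\ref{L:disc}, the second statement follows from the first, applied
  to finitely many covers. For the first, it is enough to bound the number of exceptions with
  $X/2 < |D| \le X$ when $X$ is large.

  Set $Y = (\log X)^{6/5}$ and $T = 48 \log\log X$. Let $V_1$ consist of the places in~$S$ and
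  the supersingular primes $p \le Y$, and let $V_2$ consist of all other supersingular primes.
  By~\ref{F:elkies} and partial summation,
  \[ \#V_1 \ll (\log X)^{9/10} \qquad\text{and}\qquad
     \sum_{p \in V_2} \frac{\log p}{p} \ll \frac{\log Y}{Y^{1/4}} \ll \frac{\log\log X}{(\log X)^{3/10}} \,.
  \]
  For admissible~$D$, we set
  \[ \rho(D) = \sum_{v \in V_1} \sum_{z \in Z_D} \max\{0, \lambda_v(z) - T\}
                + \sum_{p \in V_2} \Lambda_p(D) \,.
  \]
  By Propositions \ref{P:real}, \ref{P:bad} and~\ref{P:ss}, we have uniformly for $v \in V_1$ that
  \[ \sum_{z \in Z(X)} \max\{0, \lambda_v(z) - T\} = \int_T^\infty N_v(X, t) \, dt
       \ll X^{3/2} e^{-T/24} = \frac{X^{3/2}}{(\log X)^2} \,.
  \]
  Using the first bound in Proposition~\ref{P:ss} for the primes in~$V_2$, we obtain
  \begin{equation} \label{E:mean}
    \sum_{|D| \le X} \rho(D) \ll X^{3/2} \, \frac{\log\log X}{(\log X)^{3/10}} \,,
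  \end{equation}
  where the sum is over admissible~$D$.

  Now let $D$ be admissible with $X/2 < |D| \le X$, and assume that $D$ does not occur for~$E$.
  By Lemma~\ref{L:ordinary}, $\Lambda_v(D) = 0$ for all $v \notin V_1 \cup V_2$. So
  Proposition~\ref{P:height} gives
  \[ h(D) \log X \ll \sum_{v \in V_1 \cup V_2} \Lambda_v(D) \le \#V_1 \cdot \#Z_D \cdot T + \rho(D) \,. \]
  The first term on the right is $\ll h(D) (\log X)^{9/10} \log\log X$. For large~$X$, it
  follows that $\rho(D) \gg h(D) \log X$. Unless $D$ is one of the exceptions in~\ref{F:GS},
  we therefore have
  \[ \rho(D) \gg \frac{\sqrt{X} \log X}{\log\log X} \,. \]
  Comparing with~\eqref{E:mean}, we see that the number of such~$D$ is
  \[ \ll X^{1/2} + X \, \frac{(\log\log X)^2}{(\log X)^{13/10}} \ll \frac{X}{(\log X)^{5/4}} \,. \qedhere \]
\end{proof}

We can now answer the second part of Question~\ref{Q:main} for the curves in
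Remark~\ref{R:nonempty}.

\begin{Corollary} \label{C:maximal}
  Let $E$ be an elliptic curve over~$\Q$ without complex multiplication such that one of the
  following holds.
  \begin{enumerate}[\upshape(1)]
    \item $E$ has a rational isogeny of prime degree.
    \item \label{C:maximal2} $\Delta > 0$ and $\delta$ is odd.
    \item $\Delta < 0$ and $\delta \not\equiv 4 \bmod 8$.
  \end{enumerate}
  Then $\End(E_p)$ is a maximal order for infinitely many ordinary primes~$p$. For large~$x$,
  the number of such primes $p \le x$ is $\gg (\log x/\log\log x)^2$.
\end{Corollary}

\begin{proof}
  By Remark~\ref{R:nonempty} and Theorem~\ref{T:main}, there is $\eta > 0$ such that for
  large~$X$, at least $2 \eta X$ discriminants $D \in \CD$ with $|D| \le X$ occur for~$E$.
  Different discriminants come from different primes, so it remains to bound these primes.

  If $D_p = D$, then $p$ divides the numerator of~$H_D(j)$. The roots of~$H_D$ are the values
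  of the $j$-function at the points $(-b + i \sqrt{|D|})/(2a)$, where $(a, b, c)$ runs through
  the reduced forms of discriminant~$D$. On the standard fundamental domain we have
  $\log(1 + |J(\tau)|) \ll \operatorname{Im} \tau$ and $\operatorname{Im} \tau \gg 1$. So
  \[ \log p \ll \beta(D) \,, \qquad\text{where}\qquad \beta(D) = \sum_{(a,b,c)} \frac{\sqrt{|D|}}{a} \,. \]
  A reduced form satisfies $|b| \le a \le c$ and $3ac \le |D|$. Hence
  \[ \sum_{|D| \le X} \beta(D) \ll \sum_{a \le \sqrt{X}} a \cdot \frac{X}{a} \cdot \frac{\sqrt{X}}{a}
       \ll X^{3/2} \log X \,.
  \]
  So for a suitable constant $B \ge 1$, at least $\eta X$ of our discriminants come from primes
  with $\log p \le B \sqrt{X} \log X$. Now take $X = \bigl(\log x/(2B \log\log x)\bigr)^2$.
\end{proof}

The corollary applies to every curve without complex multiplication that has a nontrivial
rational torsion point, for example to~$X_0(11)$. It also applies to the curve
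$y^2 + y = x^3 - x$, which has $\Delta = 37$.

\begin{Corollary}
  The conclusion of Corollary~\ref{C:maximal} holds for a positive proportion of the elliptic
  curves $y^2 = x^3 + Ax + B$ over~$\Q$, ordered by the height $\max\{4|A|^3, 27B^2\}$.
\end{Corollary}

\begin{proof}
  A positive proportion of these curves have $B$ odd and $4A^3 + 27B^2 < 0$, and the curves
  with complex multiplication have density zero. For such $A$ and~$B$, the discriminant~$\Delta$
  is a square times the positive integer $-(4A^3 + 27B^2) \equiv 1 \bmod 4$. So
  condition~\ref{C:maximal2} holds.
\end{proof}

David and Jim\'enez Urroz~\cite{DJ} point out that no curve without complex multiplication
was known for which the discriminant of the Frobenius field lies in a prescribed residue class
for infinitely many primes. Since the bound in Theorem~\ref{T:main} is $o(X/\log X)$, we can
prescribe such a class and still ask for a maximal order of prime discriminant.

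\begin{Corollary}
  Let $E$ be an elliptic curve over~$\Q$ without complex multiplication that has a rational
  isogeny of prime degree~$\ell$. Let $M \ge 1$ be prime to~$2\ell$, and let $s$ be prime
  to~$M$. Then there are infinitely many ordinary primes~$p$ such that $-D_p$ is a prime number
  and $D_p \equiv s \bmod M$. For these primes, $\End(E_p)$ is a maximal order of odd class
  number.
\end{Corollary}

\begin{proof}
  There are $\gg X/\log X$ primes $q \le X$ with $-q \equiv 1 \bmod 8\ell$ and
  $-q \equiv s \bmod M$. For each of them, $D = -q$ satisfies~\ref{D1}. By Theorem~\ref{T:main},
  almost all of these discriminants occur for~$E$. Their class numbers are odd by genus theory.
\end{proof}

\begin{Remark}
  We end with what is not proved here. When $\CD_E$ is empty, we do not know a pointed cover with
  enough admissible discriminants; an example is the curve $y^2 + y = x^3 + x^2$ with
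  $\Delta = -43$. The lower bound in Corollary~\ref{C:maximal} is far smaller than the positive
  proportion of all primes that the conjecture in~\cite{ADHT} suggests for a typical curve.
  Finally, we have no control over the index~$b_p$, so our results do not show that
  $a_p^2 - 4p$ is squarefree infinitely often.
\end{Remark}

\end{document}
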